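# The Space Complexity of Streaming Set Cover for Every Number of Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed number $p$ of passes, we determine up to logarithmic factors the space needed to $\alpha$-approximate set cover on $m$ sets and $n$ elements. We do this for finding a cover, for estimating its size, and for deterministic algorithms. For polylogarithmic $\alpha$, the randomized complexity is $\widetilde\Theta(mn^{1/\lceil p/2\rceil})$, whereas the best previous lower bound was $\widetilde\Omega(mn^{1/p})$. Thus every second pass is essentially useless, and a two-pass algorithm must store nearly the whole input. The deterministic complexity is $\widetilde\Theta(mn/\alpha^p)$, so without randomness no constant number of passes gives a polynomial saving at polylogarithmic $\alpha$.

## 1. Introduction

A stream presents $m$ subsets of $[n]$ whose union is $[n]$. Let $\mathrm{opt}$ be the size of a smallest cover. An algorithm *finds* an $\alpha$-approximation if it outputs the indices of a cover of size at most $\alpha\cdot\mathrm{opt}$. It *estimates* within $\alpha$ if it outputs a number in $[\mathrm{opt},\alpha\cdot\mathrm{opt}]$. Randomized algorithms must succeed with probability at least $2/3$. As usual for this problem, running time is unrestricted.

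We assume $m\ge n$ throughout. Logarithms are in base 2, and tildes hide factors polylogarithmic in $m$.

### 1.1 Previous results

* **One pass.** Assadi, Khanna and Li [AKL16] proved three tight bounds for $\alpha\ll\sqrt n$: space $\widetilde\Theta(mn/\alpha)$ for finding, $\widetilde\Theta(mn/\alpha^2)$ for estimating, and $\widetilde\Theta(mn/\alpha)$ for estimating deterministically.
* **Large ratios.** Ratio $(p+1)n^{1/(p+1)}$ is achievable deterministically with $p$ passes and $\widetilde O(n)$ space, and is essentially optimal for that space. This is due to Chakrabarti and Wirth [CW16], following Emek and Rosén [ER14].
* **Multi-pass algorithms.** Element sampling [DIMV14, HIMV16, A17] gives ratio $t+\varepsilon$ with $2t+1$ passes and $\widetilde O(mn^{1/t})$ space.
* **Small ratios.** Assadi [A17] proved an $\widetilde\Omega(mn^{1/\alpha}/p)$ bound for $\alpha=o(\log n/\log\log n)$. For deterministic constant-pass algorithms, Demaine, Indyk, Mahabadi and Vakilian [DIMV14] proved $\Omega(mn/(\alpha2^\alpha))$, in the form stated in [AKL16, §6]. This is vacuous for $\alpha\ge\log n$.
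* **The best general lower bound.** Assadi and Sundaresan [AS26] proved that $p$-pass estimation needs space $\widetilde\Omega\big(m(n/\alpha^{p+1})^{1/p}\big)$ for $p\le\alpha\ll n^{1/(p+1)}$.

The last bound is optimal up to a constant factor in the number of passes. That factor appears in the exponent of $n$, so a polynomial gap in space remained for every fixed $p\ge2$. For example, the two-pass complexity of logarithmic approximation was only known to lie between roughly $m\sqrt n$ and $mn$.

### 1.2 New results

Put $q=\lceil p/2\rceil$ and define
$$
B_{\rm find}(n,\alpha)=\alpha\Big(\frac{n}{\alpha^{p+1}}\Big)^{1/q},\qquad
B_{\rm est}(n,\alpha)=\min\Big\{\frac{n}{\alpha^{p+1}},\ \alpha\Big(\frac{n}{\alpha^{p+2}}\Big)^{1/q}\Big\},\qquad
B_{\rm det}(n,\alpha)=\frac{n}{\alpha^{p}} .
$$

**Theorem 1.** For every fixed $p\ge1$ there is $c_p>0$ such that, for $q+1\le\alpha\le c_p(n/\log m)^{1/(p+1)}$, the $p$-pass space complexity is

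* $\widetilde\Theta\big(m\,B_{\rm find}(n,\alpha)\big)$ for randomized finding;
* $\widetilde\Theta\big(m\,B_{\rm est}(n,\alpha)\big)$ for randomized estimation;
* $\widetilde\Theta\big(m\,B_{\rm det}(n,\alpha)\big)$ for deterministic finding or estimation.

The case $p=1$ recovers the three bounds of [AKL16]. Slightly above the stated range of $\alpha$, space $\widetilde O(n)$ suffices [CW16]. Section 6 treats smaller constant ratios.

For polylogarithmic $\alpha\ge\log n$, the results are as follows, up to logarithmic factors.

| Passes | 1 | 2 | 3 | 4 | fixed $p$ |
|---|---|---|---|---|---|
| Previous lower bound | $mn$ | $mn^{1/2}$ | $mn^{1/3}$ | $mn^{1/4}$ | $mn^{1/p}$ |
| Randomized complexity | $mn$ | $mn$ | $mn^{1/2}$ | $mn^{1/2}$ | $mn^{1/\lceil p/2\rceil}$ |
| Deterministic complexity | $mn$ | $mn$ | $mn$ | $mn$ | $mn$ |

Our main contribution is the lower bounds, which also hold for growing $p$.

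**Theorem 2.** Let $p\ge1$ and $\alpha\ge1$, and put
$$k=\lceil 64\alpha p\rceil,\qquad h=2000pk,\qquad n'=n/\log m .$$
Suppose $h^{p+1}\le n'$. Then a $p$-pass algorithm with ratio $\alpha$ needs space

* **(a)** $\Omega\big(m\,B_{\rm find}(n',h)/p^4\big)$ for randomized finding;
* **(b)** $\Omega\big(m\,B_{\rm est}(n',h)/p^4\big)$ for randomized estimation;
* **(c)** $\Omega\big(m\,B_{\rm det}(n,h)/p^4\big)$ for deterministic estimation.

The implied constants are absolute. Parts (a) and (b) also hold when the sets arrive in a uniformly random order, the same in every pass, provided the error probability is at most $\frac13(4p)^{-(p+1)}$.

Part (a) does not require the algorithm to say which set covers each element.

For $m=\mathrm{poly}(n)$ and fixed $\varepsilon>0$, part (c) implies that a deterministic polylogarithmic approximation in space $mn^{1-\varepsilon}$ needs $\Omega(\log n/\log\log n)$ passes. With that order of passes, space $\widetilde O(n)$ already suffices [CW16]. In contrast, a randomized algorithm reaches $\widetilde O(m\sqrt n)$ in three passes.

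The matching algorithms in Section 5 combine known ingredients, with the passes counted exactly.

### 1.3 The idea

The stream consists of $p$ blocks followed by a large set $T$. Each block hides one special set among random decoys. The special set of block $j$ is a one-time-pad encryption of a set $D_{j-1}$, under a key that determines a set $D_j$. The set $T$ is the complement of $D_p$. Together, these sets cover everything except $D_0\cap\dots\cap D_p$.

The blocks arrive in the wrong order, so each pass removes one layer of encryption. To get ahead, an algorithm must remember something about a special set before it knows the key. Lemma 4 shows that the cost of doing this is governed by the *product* of the densities of the key and the plaintext. Hence only products of two consecutive densities must be small. The universe shrinks by a large factor once every two passes, which gives the exponent $1/\lceil p/2\rceil$.

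Several ingredients come from earlier work. Nested universes revealed at the end of a pass appear in [CW16], and their realization by marginally random sets appears in [AS26]. Hiding a few uncovered elements comes from the Trap problem of [AKL16]. Our hybrid argument is a form of round elimination [MNSW98].

## 2. Conventions and lazy runs

The lower bounds allow any algorithm that keeps an $s$-bit state between consecutive sets. Its transitions may depend on the pass, the position in the stream, and a free random string. Its output is a function of the final state and that string.

We write $\mathbb I$ for mutual information and $\mathrm{TV}$ for total variation distance. Besides the chain rule and data processing, we use these standard facts.

* **Pinsker's inequality:** $\mathrm{TV}(P,P')\le\sqrt{\mathrm{KL}(P\|P')/2}$.
* **Change of measure:** $P(\mathcal B)\log(1/P'(\mathcal B))\le \mathrm{KL}(P\|P')+1$ for every event $\mathcal B$.
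* **Chernoff bounds:** a sum $Y$ of independent indicators with mean $\mu$ satisfies $\Pr[Y\ge2\mu]\le e^{-\mu/3}$, $\Pr[Y\le\mu/2]\le e^{-\mu/8}$, and $\Pr[Y\ge t]\le2^{-t}$ for $t\ge6\mu$.

Sections 2–4 use the parameters of Theorem 2. Split the stream into *blocks* $1,\dots,p$ of $r=\lfloor m/(p+1)\rfloor$ sets each, followed by a *tail* of the remaining sets. Since $m\ge n\ge h^2\log m$,
$$r\ge \frac m{4p}\ge500hk\log m. \tag{1}$$
For a block $A$, write $A[i]$ for its $i$-th set and $A[<i]$ for the sets before it.

Fix the algorithm's random string. Call the visit to block $j$ in pass $t$ *early* if $t\le p+1-j$, and *late* otherwise. Block 1 has no late visits.

In a **lazy run**, block $j$ has two versions. A *draft* $\tilde A_j$ is read in early visits, and a *final version* $A_j$ is read in late visits. Let $\mathcal C_j$ be the set of block contents that would cause the same transition, from entry state to exit state, in every early visit to block $j$. Then $\tilde A_j\in\mathcal C_j$, and we require $A_j\in\mathcal C_j$.

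All our lazy runs are generated by data $W_0,\dots,W_p$ such that:

* $W_j$ includes the draft $\tilde A_j$, for $j\ge1$;
* $A_j$ is a function of $(\mathcal C_j,W_j,W_{j-1})$;
* the tail is a function of $W_p$.

The random seeds used to choose $A_j$ and the tail are included in $W_j$ and $W_p$, respectively.

**Lemma 3.**

1. A lazy run ends in the same state as the ordinary run on $(A_1,\dots,A_p,\text{tail})$.
2. Fix $j$ and $\Xi_j=(\tilde A_1,\dots,\tilde A_{j-1},W_{j+1},\dots,W_p)$. The list of exit states of the early visits to block $j$ is then a function $M(\tilde A_j)$ taking at most $2^{ps}$ values. This list determines all states at block boundaries up to the end of the last such visit. Moreover,
$$\mathcal C_j=\{a:M(a)=M(\tilde A_j)\}.$$

*Proof.* Part 1 follows by induction along the run, since $A_j\in\mathcal C_j$.

For part 2, stop the run after block $j$ in pass $p+1-j$. So far, all visits to blocks $l\le j+1$ have been early. Any late visit was to a block $l\ge j+2$, whose final version is determined by earlier states and by $W_l,W_{l-1}$. Both of these belong to $\Xi_j$. The tail has been read only if $j<p$, in which case $\Xi_j$ determines it.

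Thus every transition outside block $j$ is determined by $\Xi_j$ and earlier states. By induction, the run so far is a function of $\tilde A_j$, and it can be reconstructed from $M(\tilde A_j)$. Two drafts with the same value of $M$ therefore cause the same transitions. Conversely, using any $a\in\mathcal C_j$ as the draft reproduces the run. ∎

## 3. The randomized lower bounds

### 3.1 Encrypting a set

Let $\gamma=2/h$. A *$\gamma$-random set* contains each element of $[n]$ independently with probability $\gamma$. We identify sets with their indicator vectors.

For $D\subseteq[n]$ and $0<\rho\le1/h$, define a distribution $\mathcal E_\rho(D)$ on triples $(A,i^*,K)$ as follows.

* The *key* $K\in\{+,-,\bot\}^n$ has independent coordinates, with $\Pr[K_e=+]=\Pr[K_e=-]=\rho$.
* The *special position* $i^*\in[r]$ is uniform and independent of $K$.
* The *special set* $X=A[i^*]$ is built coordinate by coordinate:
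  * if $K_e=+$, then $e\in X$ exactly when $e\notin D$;
  * if $K_e=-$, then $e\in X$ exactly when $e\in D$;
  * if $K_e=\bot$, then $e\in X$ independently with probability $(\gamma-\rho)/(1-2\rho)$.
* The other $r-1$ sets of $A$, called *decoys*, are independent $\gamma$-random sets.

The set $X$ is $\gamma$-random for every $D$. Bayes' rule therefore gives an equivalent **reverse description**. Draw $r$ independent $\gamma$-random sets and an independent uniform position $i^*$, and put $X=A[i^*]$. Independently for each $e$, let $K_e\ne\bot$ with probability $\rho/\gamma$ if $e\in X$, and with probability $\rho/(1-\gamma)$ otherwise. When $K_e\ne\bot$, its sign is $+$ if $e$ lies in exactly one of $X$ and $D$, and $-$ otherwise.

The next lemma is the heart of the proof. It is essential that its weights do not depend on $D$.

**Lemma 4.** Let $M$ be a function on blocks taking at most $2^C$ values, and fix $\rho$. There are weights $w_1,\dots,w_n\ge0$ with $\sum_e w_e\le2C/r$ such that the following holds for every $D\subseteq[n]$. The laws of
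$$\big(M(A),\ i^*,\ A[<i^*],\ K\big)$$
under $\mathcal E_\rho(D)$ and $\mathcal E_\rho(\emptyset)$ are at total variation distance at most $\sqrt{h\rho\, w(D)}$, where $w(D)=\sum_{e\in D}w_e$. By symmetry, the same statement holds with $A[>i^*]$ in place of $A[<i^*]$.

*Proof.* Work under $\mathcal E_\rho(\emptyset)$. Write $M=M(A)$, $Z=(i^*,A[<i^*])$, and $\lambda=\rho/\gamma=h\rho/2\le1/2$. The set $X$ is independent of $Z$, and the chain rule gives
$$\mathbb I(X;M\mid Z)=\frac1r\sum_{i=1}^r\mathbb I(A[i];M\mid A[<i])\le \frac Cr .$$

Generate the key in two steps. First, independently for each $e$, let $Y_e=X_e$ with probability $\lambda$, and let $Y_e$ be erased otherwise. Second, if $Y_e=1$, set $K_e=+$. If $Y_e=0$, set $K_e=-$ with probability $\gamma/(1-\gamma)$. In all other cases set $K_e=\bot$. This agrees with the reverse description. Define
$$w_e=\mathbb I(X_e;M\mid Z,X_{<e},Y_{>e}).$$

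*The total weight.* The erasure coins are independent of $(A,i^*)$. Conditioning on $Y_{<e}$ therefore adds nothing once $X_{<e}$ is given. Conditioning on $Y_e$ reveals $X_e$ with probability $\lambda$ and otherwise has no effect. Hence
$$(1-\lambda)\sum_ew_e=\sum_e\mathbb I(X_e;M\mid Z,X_{<e},Y)=\mathbb I(X;M\mid Z,Y).$$
The right side is at most $\mathbb I(X,Y;M\mid Z)=\mathbb I(X;M\mid Z)\le C/r$. So $\sum_e w_e\le 2C/r$.

*The key on $D$ is almost independent of the rest.* Let $K_{-e}$ be the key without coordinate $e$. The symbol $K_e$ is generated from $Y_e$, and $K_{-e}$ is generated from $(X_{<e},Y_{>e})$, using independent coins. Data processing gives
$$\mathbb I(K_e;M,K_{-e}\mid Z)\le\mathbb I(Y_e;M,X_{<e},Y_{>e}\mid Z)=\lambda\,\mathbb I(X_e;M,X_{<e},Y_{>e}\mid Z)=\lambda w_e .$$
Let $K_D$ and $K_{\bar D}$ be the restrictions of $K$ to $D$ and its complement. Since $K_D$ is independent of $(Z,K_{\bar D})$, the chain rule yields
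$$\mathbb I(K_D;M,Z,K_{\bar D})=\mathbb I(K_D;M\mid Z,K_{\bar D})\le\sum_{e\in D}\mathbb I(K_e;M,K_{-e}\mid Z)\le\lambda w(D).$$

*Changing the plaintext.* Let $P$ be the law of $(M,Z,K)$. Let $P'$ be the law obtained by replacing $K_D$ with an independent copy. Pinsker's inequality gives $\mathrm{TV}(P,P')\le\sqrt{\lambda w(D)/2}$.

By the reverse description, the law of $(M,Z,K)$ under $\mathcal E_\rho(D)$ is obtained from $P$ by flipping all signs on $D$. This bijection preserves $P'$. By the triangle inequality, the required distance is at most $2\sqrt{\lambda w(D)/2}=\sqrt{h\rho\,w(D)}$. ∎

### 3.2 The instance

We will choose $B\ge1$ and positive densities $\rho_0,\dots,\rho_p$ satisfying
$$\rho_j\le\frac1h\quad\text{and}\quad\rho_{j-1}\rho_j\le\frac1{hB}\quad(1\le j\le p),\qquad N:=n\rho_1\cdots\rho_p=h\log m. \tag{2}$$

Start with a random set $D_0$ such that $\Pr[e\in D_0]\le\rho_0$ for all $e$. For $j=1,\dots,p$, draw
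$$(A_j,i_j,K_j)\sim\mathcal E_{\rho_j}(D_{j-1})$$
with fresh randomness, and put
$$X_j=A_j[i_j],\qquad D_j=\{e:K_j(e)=+\}.$$
The tail contains $T=[n]\setminus D_p$ at a uniform position. Its other sets are fresh $\gamma$-random decoys.

The keys, the special positions, the decoys and $D_0$ are mutually independent. Call $Q=D_1\cap\dots\cap D_p$ the *core*. By construction, $D_j\setminus X_j=D_j\cap D_{j-1}$. Applying this for $j=p,\dots,1$ gives
$$[n]\setminus(T\cup X_1\cup\dots\cup X_p)=Q\cap D_0. \tag{3}$$

**Lemma 5.** With probability at least $0.99$, all of the following hold:

1. $|Q|\ge N/2$.
2. Any $k$ or fewer decoys cover fewer than $N/100$ elements of $Q$.
3. Every element belongs to some decoy.

*Proof.* The size of $Q$ is binomial with mean $N$, so item 1 fails with probability at most $e^{-N/8}$.

For $k$ fixed decoys, the number of covered core elements is binomial with mean at most $k\gamma N\le N/1000$. So item 2 fails with probability at most $m^k2^{-N/100}\le m^{-19k}$.

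Item 3 fails with probability at most $n(1-\gamma)^{r-1}$. By (1) and (2), these three probabilities sum to less than $0.01$. ∎

### 3.3 The algorithm learns almost nothing about $D_0$

Define the *view* $V^<$ to consist of:

* the algorithm's random string and final state;
* all keys and special positions, including the position of $T$;
* the blocks $A_2,\dots,A_p$ and the tail;
* the sets $A_1[<i_1]$.

Define $V^>$ in the same way using $A_1[>i_1]$.

**Proposition 6.** Assume (2) and $s\le rB/(2000p^3)$. For each view $V\in\{V^<,V^>\}$ there is a distribution $\nu$, not depending on the law of $D_0$, such that
$$\mathrm{TV}\big(\mathrm{Law}(D_0,V),\ \mathrm{Law}(D_0)\otimes\nu\big)\le0.05 .$$

*Proof.* It suffices to prove this for each fixed random string. We treat $V^<$; the other case is symmetric.

*The hybrids.* Define lazy runs $H_p,\dots,H_0$. In $H_j$, block $l$ is generated as follows.

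* If $l\le j$, draw $(\tilde A_l,i_l,K_l)\sim\mathcal E_{\rho_l}(D_{l-1})$ and put $A_l=\tilde A_l$.
* If $l>j$, draw $(\tilde A_l,i_l,K_l)\sim\mathcal E_{\rho_l}(\emptyset)$ independently. After the early visits, draw $A_l$ from $\mathcal E_{\rho_l}(D_{l-1})$ conditioned on the values $i_l,K_l$ and on $A_l\in\mathcal C_l$. If this event has probability zero, put $A_l=\tilde A_l$.

The sets $D_l$ and the tail are defined from the keys as before. The view uses the final versions of blocks $2,\dots,p$ and the *draft* of block 1. Lemma 3 applies with $W_0=D_0$ and $W_l=(\tilde A_l,i_l,K_l,\text{seeds})$.

The hybrid $H_p$ is the real experiment. In $H_0$, the set $D_0$ affects only the final version of block 1, which is never read and is not part of the view. So we take $\nu$ to be the law of $V$ in $H_0$. Let $\delta_j$ be the distance between the laws of $(D_0,V)$ in $H_j$ and $H_{j-1}$.

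*Step 1: reduction to Lemma 4.* The variable $\Theta=(W_l)_{l\ne j}$ has the same law in $H_j$ and $H_{j-1}$. It determines $D_{j-1}$. It also contains $\Xi_j$, which determines the function $M$ of Lemma 3. Let $w$ be the weights that Lemma 4 assigns to this function. They depend only on $\Xi_j$, and their sum is at most $2ps/r$.

Given $\Theta$, the triple $(\tilde A_j,i_j,K_j)$ has law $\mathcal E_{\rho_j}(D_{j-1})$ in $H_j$ and law $\mathcal E_{\rho_j}(\emptyset)$ in $H_{j-1}$. Put $R=(\Theta,M(\tilde A_j),i_j,K_j)$. By Lemma 4, the two laws of $(R,\tilde A_j[<i_j])$ are at distance at most
$$\mathbb E\min\Big\{1,\sqrt{h\rho_j\,w(D_{j-1})}\Big\}. \tag{4}$$

We claim that (4) also bounds $\delta_j$. By Lemma 3, $R$ determines the run through the last early visit to block $j$. It therefore determines $\mathcal C_l$ for all $l\ge j$, and the final versions of all blocks other than $j$. It also determines the tail, apart from an independent seed when $j=p$.

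* Suppose $j=1$. Block 1 has no late visits. So in both hybrids, $(D_0,V)$ is obtained from $(R,\tilde A_1[<i_1])$ by the same rule.
* Suppose $j\ge2$, and fix a value of $R$ with positive probability in $H_j$. In $H_j$, conditioning on $M(\tilde A_j)$ is the same as conditioning on $A_j\in\mathcal C_j$, by Lemma 3. So the conditional law of $A_j$ is exactly the law from which $H_{j-1}$ draws it. In both hybrids, $(D_0,V)$ is then obtained from $(R,A_j)$ by the same rule.

In either case, data processing proves the claim.

*Step 2: the weights do not concentrate on $D_{j-1}$.* We show that, except with probability $ne^{-\gamma r/3}$ over $\Xi_j$,
$$\Pr[e\in D_{j-1}\mid\Xi_j]\le2\rho_{j-1}\qquad\text{for all }e. \tag{5}$$
For $j=1$, this holds because $D_0$ is independent of $\Xi_1$.

For $j\ge2$, let $f_e$ be the fraction of sets in $\tilde A_{j-1}$ that contain $e$. These sets are independent and $\gamma$-random. So, except with probability $ne^{-\gamma r/3}$, we have $f_e\le2\gamma$ for all $e$.

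Condition on $\Xi_j$ and also on $D_{j-2}$. The variables $W_{j+1},\dots,W_p$ are independent of all lower levels. By the reverse description, $i_{j-1}$ is still uniform, and the conditional probability that $K_{j-1}(e)=+$ equals
$$\rho_{j-1}\frac{f_e}{\gamma}\quad\text{if }e\notin D_{j-2},\qquad\qquad \rho_{j-1}\frac{1-f_e}{1-\gamma}\quad\text{if }e\in D_{j-2}.$$
Both are at most $2\rho_{j-1}$. Averaging over $D_{j-2}$ proves (5).

*Step 3: summation.* When (5) holds,
$$\mathbb E[w(D_{j-1})\mid\Xi_j]\le4\rho_{j-1}ps/r.$$
Jensen's inequality, (4) and (2) now give
$$\delta_j\le2\sqrt{\frac{ps}{rB}}+ne^{-\gamma r/3}.$$
By the assumption on $s$ and by (1), $\sum_j\delta_j\le2/\sqrt{2000}+0.001<0.05$. ∎

### 3.4 Estimation: proof of Theorem 2(b)

Let $x=n'/h^{p+1}\ge1$ and $B=B_{\rm est}(n',h)$. If $x\le h$, then $B=x$. Otherwise $B=h(x/h)^{1/q}\ge h$. In both cases $B\ge1$ and
$$B\max\{1,B/h\}^{q-1}=x .$$
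Choose
$$\rho_0=1,\qquad\rho_1=\frac1{hB},\qquad\rho_j=\frac1h\ \text{ for even }j\ge2,\qquad\rho_j=\frac1{\max\{h,B\}}\ \text{ for odd }j\ge3 .$$
Then $(\rho_1\cdots\rho_p)^{-1}=h^px=n'/h$, and (2) holds.

If $D_0=\emptyset$, then (3) gives $\mathrm{opt}\le p+1$. The estimate is therefore at most $k$ with probability at least $2/3$.

If $D_0=[n]$, then by (3) only decoys cover elements of $Q$. By Lemma 5, with probability at least $0.99$ the instance is feasible and $\mathrm{opt}>k$. The estimate is therefore at most $k$ with probability at most $1/3+0.01$.

If $s\le rB/(2000p^3)$, Proposition 6 says that these two probabilities differ by at most $0.1$, a contradiction. Hence $s=\Omega(mB/p^4)$. ∎

### 3.5 Finding a cover: proof of Theorem 2(a)

Let $B=B_{\rm find}(n',h)\ge h$. For $j\ge1$, put $\rho_j=1/B$ if $j$ is odd and $\rho_j=1/h$ if $j$ is even. Then
$$(\rho_1\cdots\rho_p)^{-1}=B^qh^{p-q}=n'/h,$$
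so $N=h\log m$. Let $D_0$ contain each element independently with probability $\rho_0=10/N\le1/h$. Again (2) holds.

The size of $Q\cap D_0$ is binomial with mean 10, so it lies in $[1,60]$ with probability at least $0.99$. If this and the conclusions of Lemma 5 hold, then (3) gives $\mathrm{opt}\le p+61\le64p$. A correct output then has at most $k$ sets, and it must use a decoy to cover an element of $Q\cap D_0$.

For a view $V$, let $L(V)$ be the set of core elements covered by those output decoys whose contents appear in $V$. If this set has at least $N/100$ elements, redefine $L(V)=\emptyset$. Note that $L(V)$ is a function of $V$.

Every decoy appears in $V^<$ or in $V^>$. So, using Lemma 5(2), with probability at least $2/3-0.02>0.64$ one of $L(V^<)$ and $L(V^>)$ meets $D_0$. Hence one of the two views satisfies
$$\Pr[L(V)\cap D_0\ne\emptyset]\ge0.32 .$$

If $D_0$ were independent of $V$, this probability would be at most $(N/100)\rho_0=0.1$. So if $s\le rB/(2000p^3)$, Proposition 6 bounds it by $0.15$, a contradiction. Hence $s=\Omega(mB/p^4)$. ∎

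### 3.6 Random order

The two proofs above use only that the error is at most $1/3$ on the distributions of Section 3.2.

Shuffle such an instance uniformly. With probability at least $(r/m)^{p+1}\ge(4p)^{-(p+1)}$, each $X_j$ lands in block $j$ and $T$ lands in the tail. The decoys are independent and identically distributed, so conditioned on this event the shuffled stream has exactly the original distribution. An algorithm with error at most $\frac13(4p)^{-(p+1)}$ in random order therefore has error at most $1/3$ on that distribution. This proves the last sentence of Theorem 2.

## 4. The deterministic lower bound

We prove Theorem 2(c). Fix a deterministic algorithm that estimates within $\alpha$. We use a lazy run to build two instances on which it gives the same answer.

**The sets.** In this section let $N=\lfloor n/h^p\rfloor$, so that $N\ge1000pk\log m$. Put $U_j=[N]\times[h]^j$. The universe is $U_p$. Any leftover elements are placed in $T$ only and play no further role.

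A function $f:U_{j-1}\to[h]$ represents the *level-$j$ set*
$$\{(u,z_1,\dots,z_p)\in U_p:\ z_j=f(u,z_1,\dots,z_{j-1})\}.$$
Block $j$ consists of $r$ level-$j$ sets.

**The lazy run.** Let each draft $\tilde A_j$ consist of $r$ uniformly random functions, and let $i_j\in[r]$ be uniform, all independently. Write $g_j=\tilde A_j[i_j]$. Let $D_j\subseteq U_j$ be the graph of $g_j$, and put $D_0=U_0$.

The tail consists of $T=[n]\setminus D_p$, the $h$ level-1 sets given by constant functions, and empty sets. The constant functions make every instance feasible.

Choose the final version $A_j$ uniformly among all tuples $a\in\mathcal C_j$ of level-$j$ sets such that
$$a[i_j]=g_j\quad\text{on }U_{j-1}\setminus D_{j-1}. \tag{6}$$
Such a tuple exists, because the draft is one.

**The final instance always has a small cover.** First consider the instance $(\tilde A_1,A_2,\dots,A_p,\text{tail})$. We claim that the sets $T,g_1,A_2[i_2],\dots,A_p[i_p]$ cover it.

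Take $y\in D_p$, and let $y^{(l)}\in U_l$ denote its prefixes. Let $j\ge1$ be least such that $y^{(l)}\in D_l$ for all $l\ge j$. If $j=1$, then $g_1$ covers $y$. Otherwise $y^{(j-1)}\notin D_{j-1}$ and $y^{(j)}\in D_j$, so (6) shows that $A_j[i_j]$ covers $y$. This proves the claim.

The algorithm's answer on this instance is therefore at most $\alpha(p+1)\le k$. Both $\tilde A_1$ and $A_1$ lie in $\mathcal C_1$, and block 1 has no late visits. So the algorithm gives the same answer on the final instance $(A_1,\dots,A_p,\text{tail})$. Since the algorithm never errs, the final instance has a cover of size at most $k$ for every outcome of our random choices.

**The core.** Define vectors $c_1,\dots,c_p\in[h]^N$ recursively by
$$c_j(u)=g_j\big(u,c_1(u),\dots,c_{j-1}(u)\big).$$
None of the $N$ *core points* $(u,c_1(u),\dots,c_p(u))$ lies in $T$.

Let $\mathcal B_j$ be the event that some $k$ or fewer level-$j$ sets of the final instance cover at least $N/p$ core points. By the previous paragraph, at least one of these events always occurs, so
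$$\sum_{j=1}^p\Pr[\mathcal B_j]\ge1. \tag{7}$$

The event $\mathcal B_j$ depends only on $c_j$ and $(A_j,c_{<j})$. Suppose for a moment that $c_j$ were uniform and independent of $(A_j,c_{<j})$. Then $k$ fixed level-$j$ sets would cover each core point independently, with probability at most $k/h=1/(2000p)$. The probability of $\mathcal B_j$ would be at most
$$m^k2^{-N/p}\le2^{-N/(2p)}. \tag{8}$$

**The information bound.** Let $\Theta$ consist of the drafts, positions and seeds of all levels other than $j$. It is independent of $(\tilde A_j,i_j)$. It determines $D_{j-1}$, $c_{<j}$, and the function $M$ of Lemma 3. Write $M=M(\tilde A_j)$, and let $G$ be the restriction of $g_j$ to $U_{j-1}\setminus D_{j-1}$.

The vector $c_j$ lists the values of $g_j$ at $N$ distinct points of $D_{j-1}$, and $\Theta$ determines these points. So $c_j$ is uniform and independent of $(\Theta,i_j,G)$. By Lemma 3, $A_j$ is generated from $(\Theta,i_j,G,M)$ and an independent seed. Therefore
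$$
\begin{aligned}
\mathbb I(c_j;A_j,c_{<j})&\le\mathbb I(c_j;\Theta,i_j,G,M)=\mathbb I(c_j;M\mid\Theta,i_j,G)\\
&\le\mathbb I(g_j;M\mid\Theta,i_j)=\frac1r\sum_{i=1}^r\mathbb I(\tilde A_j[i];M\mid\Theta)\le\frac{ps}{r}.
\end{aligned}
$$
The last inequality uses the independence of the $r$ functions in the draft.

Change of measure and (8) give
$$\Pr[\mathcal B_j]\le\frac{2p}{N}\Big(\frac{ps}r+1\Big).$$
By (7), $ps/r+1\ge N/(2p^2)$. Since $N\ge4p^2$, we conclude that
$$s\ge\frac{rN}{4p^3}=\Omega\Big(\frac{mn}{p^4h^p}\Big).\qquad∎$$

## 5. Matching algorithms

The ingredients are threshold greedy [CW16] and element sampling with pruning [DIMV14, HIMV16, AKL16, A17]. A similar combination appears in [AS26]. We give the details because we need the exact number of passes.

**Proposition 7.** Let $1\le p\le n$ and $\beta>0$. There are $p$-pass algorithms with ratio $q+2(p+1)\beta$ and space $\widetilde O(m(B+1))$, where

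* $B=B_{\rm find}(n,\beta)$ for randomized finding;
* $B=B_{\rm est}(n,\beta)$ for randomized estimation;
* $B=B_{\rm det}(n,\beta)$ for deterministic finding.

The randomized algorithms fail with probability $O(1/m)$.

*Proof.* Run the procedure below in parallel for each power of two $\kappa\le2n$, and return the smallest answer. Call $\kappa$ *good* if $\mathrm{opt}\le\kappa<2\,\mathrm{opt}$. Each copy stores its uncovered set $U$ and a bound $u$, initially $n$. It aborts if $|U|>u$ at the start of an operation.

A **pruning pass** selects each arriving set $S$ with $|S\cap U|\ge u/(\beta\kappa)$ and removes its elements from $U$. It selects at most $\beta\kappa$ sets. Afterwards, every set has fewer than $u/(\beta\kappa)$ elements in $U$. For good $\kappa$, this gives $|U|\le u/\beta$.

A **sampling pass at rate $\sigma$** first samples $R\subseteq[n]$, including each element independently with probability $\min\{1,\sigma\}$. It then performs a pruning pass, during which it stores the *trace* $S\cap U\cap R$ of every unselected set. Each trace has expected size at most $\sigma u/(\beta\kappa)$. At the end it computes a minimum cover $\mathcal F$ of $U\cap R$, and aborts if $|\mathcal F|>\kappa$. We always have $|\mathcal F|\le\mathrm{opt}$.

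Let $\ell=10\ln m$. The final $U$ is independent of $R$. A fixed family that misses more than $\ell\kappa/\sigma$ elements of $U$ therefore covers $U\cap R$ with probability at most $e^{-\ell\kappa}$. Take a union bound over the at most $(m+1)^\kappa$ families of size at most $\kappa$. Except with probability $m^{-8}$, the pass either aborts or produces an $\mathcal F$ that misses at most $\ell\kappa/\sigma$ elements of $U$.

We use four operations.

* **Prune** (one pass). Make a pruning pass and replace $u$ by $u/\beta$.
* **Reduce** (two passes). Make a sampling pass at rate $\ell B\beta\kappa/u$. In the next pass, select the sets of $\mathcal F$ and remove their elements from $U$. Replace $u$ by $u/(B\beta)$.
* **Finish** (one pass, when $u\le B\beta$). Make a sampling pass at rate 1. Output the selected sets together with $\mathcal F$. This operation is deterministic and produces a cover.
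* **Estimate** (one pass, when $u\le B\beta^2$). Make a sampling pass at rate $\ell/\beta$. Output the number of selected sets plus $|\mathcal F|+\beta\kappa$. This is at least $\mathrm{opt}$, because at most $\beta\kappa$ elements remain and each can be covered by one set.

In every case, traces have expected size at most $\ell B$. We abort if a trace exceeds $6\ell(B+1)$ elements, which has probability at most $2^{-6\ell}$ per trace. This enforces the space bound.

We use two schedules for the first $p-1$ passes.

1. Prune $p-1$ times, leaving $u=n/\beta^{p-1}$. Then Finish applies with $B=n/\beta^p$, and Estimate applies with $B=n/\beta^{p+1}$.
2. Prune once if $p$ is even, and Reduce $q-1$ times, leaving $u=n/(B^{q-1}\beta^{p-q})$. Then Finish applies with $B=\beta(n/\beta^{p+1})^{1/q}$, and Estimate applies with $B=\beta(n/\beta^{p+2})^{1/q}$.

With probability $1-O(1/m)$, every answer is a valid cover or a valid upper bound on $\mathrm{opt}$, and the good copy does not abort. Its answer is at most
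$$q\cdot\mathrm{opt}+(p+1)\beta\kappa\le\big(q+2(p+1)\beta\big)\mathrm{opt}.\qquad∎$$

**Proof of Theorem 1.** Take $\beta=(\alpha-q)/(2(p+1))$. For $\alpha\ge q+1$, this is at least $\alpha/(2(p+1)^2)$. For fixed $p$, both $\beta$ and $h$ are therefore $\Theta(\alpha)$.

For small enough $c_p$, the hypothesis of Theorem 2 holds, and all three quantities $B$ are $\Omega(1)$. So Theorem 2 and Proposition 7 match up to logarithmic factors. Finding a cover also estimates its size, so the deterministic bounds apply to both tasks. ∎

**Growing $p$.** The exponent of $\alpha$ in $B_{\rm find}$ lies in $[-2,-1]$, and $h/\beta=\mathrm{poly}(p)$. The hypothesis of Theorem 2 also forces $p\le\log n$. Hence, for $\alpha\ge q+1$, the bound for finding is tight up to polylogarithmic factors for all $p$ in the range of Theorem 2. For growing $p$, the other two bounds are tight up to polylogarithmic factors in space and a $\mathrm{poly}(p)$ factor in $\alpha$.

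## 6. Small constant ratios

For $\alpha<q$, the obstruction found in [A17] dominates ours. Combining the two determines the complexity for every non-integer constant ratio.

**Corollary 8.** Fix $p\ge1$ and a non-integer $\alpha>1$, and let $n\le m\le\mathrm{poly}(n)$. The randomized $p$-pass space complexity of both finding and estimating is
$$\widetilde\Theta\big(m\,n^{1/\min\{\lceil p/2\rceil,\lfloor\alpha\rfloor\}}\big).$$

*Proof.* Let $t=\lfloor\alpha\rfloor$ and $q'=\min\{q,t\}$. For the upper bound, apply Proposition 7 with $2q'-1$ passes and the positive constant $\beta=(\alpha-q')/(4q')$.

Theorem 2(b) gives the lower bound $\widetilde\Omega(mn^{1/q})$. To obtain $\widetilde\Omega(mn^{1/t})$, we adapt the construction of [A17]. In the Tribes problem, Alice has sets $x_1,\dots,x_a\subseteq[b]$ and Bob has sets $y_1,\dots,y_a\subseteq[b]$. They must decide whether $x_i\cap y_i\ne\emptyset$ for all $i$. This requires $\Omega(ab)$ bits of bounded-error randomized communication [JKS03].

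Take $a=\lfloor m/2\rfloor$ and independent public random maps $\phi_i:[n]\to[3b]$. Alice's $i$-th set is the complement of $\phi_i^{-1}(x_i\cup(b,2b])$. Bob's $i$-th set is the complement of $\phi_i^{-1}(y_i\cup(2b,3b])$. The instance is feasible with probability $1-o(1)$.

If some $x_i\cap y_i$ is empty, then $\mathrm{opt}\le2$. Otherwise, consider any $2t+1$ sets. They include both sets of at most $t$ indices, so they miss each element independently with probability at least $(3b)^{-t}3^{-(2t+1)}$. Take $b=\lfloor c(n/\log m)^{1/t}\rfloor$ for a small enough $c=c(t)>0$. A union bound gives $\mathrm{opt}\ge2t+2>2\alpha$ with probability $1-o(1)$.

An $\alpha$-estimator therefore solves Tribes with $O(ps)$ bits, so $s=\Omega(mb/p)$. ∎

Theorem 1 and Corollary 8 leave the integer ratios $2\le\alpha\le\lceil p/2\rceil$ unresolved. We also do not know whether the random-order bounds hold with error $1/3$ and only polynomial dependence on $p$.
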